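\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\av}[1]{\langle #1\rangle}
\begin{document}

\title{Smooth families of standing gravity waves in water of finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Because of small divisors, standing gravity waves on a perfect fluid have been
constructed only for amplitudes in totally disconnected sets. We prove that in
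finite depth they also form smooth curves. The squared frequency of the wave,
as measured by short waves riding on it, is held at a rational value, and the
ratio of depth to wavelength serves as bifurcation parameter. For every rational
value in $(0,1)$, the curves cover all small amplitudes outside a sequence of
narrow windows, whose positions we compute.
\end{abstract}

\section*{Introduction}

Formal expansions of standing water waves were computed in \cite{PP} for deep
water and in \cite{TK} for finite depth. It was observed in \cite{Co} that
their divisors vanish on a dense set of depths. Existence was finally proved by
Nash--Moser methods, in \cite{PT} for finite depth and in \cite{IPT} for deep
water. As Wilkening and Yu point out in \cite[Section 1]{WY}, these proofs
confine the amplitude to a totally disconnected set. They ask whether resonance
really causes a complete loss of smoothness in the dependence on the amplitude,
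or whether this is a by-product of the method. We show that in finite depth the
loss is not complete: standing waves exist in smooth families parameterized by
intervals of amplitudes.

Consider a two-dimensional irrotational flow without surface tension in
$-h<y<\eta(t,x)$. Let $\psi$ be the potential on the surface, and let
$G=G(\eta,h)$ be the Dirichlet--Neumann operator. The Euler equations for
$u=(\eta,\psi)$ are
\begin{equation}\label{WW}
F(u,g,h):=\left(\eta_t-G\psi,\quad
\psi_t+g\eta+\frac{\psi_x^2}{2}-\frac{(G\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}
\right)=0 .
\end{equation}
We choose units in which the wavelength and the period are $2\pi$, so that $g$
and $h$ are dimensionless. A \emph{standing wave} is a smooth solution on $\T^2$
such that
\begin{equation}\label{sym}
\eta(t,x)=\eta(-t,x)=\eta(t,-x),\qquad \psi(t,x)=-\psi(-t,x)=\psi(t,-x).
\end{equation}
Its \emph{amplitude} $\ell(u)$ is the coefficient of $\cos t\cos x$ in $\eta$.

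Our starting point is the treatment of a vortex filament pair in \cite{GA},
which builds on \cite{Ki}. There the frequency is kept rational, so that the
principal part of the linear operator has its spectrum in a lattice. A term of
lower order moves the spectrum away from zero, and the distance between the
filaments replaces the frequency as bifurcation parameter. Equation (\ref{WW})
is quasilinear, and the frequency that governs its divisors depends on the
solution. It is this frequency that we keep rational, while the depth plays the
role of the distance.

\begin{theorem}\label{main}
Let $\beta=p/q\in(0,1)$ be rational and let $\tanh h_0=\beta$. Denote by
$(j_n,k_n)=(nj_1,n^2k_1)$ the solutions of $k=\beta j^2$ in positive integers.
There are an integer $n_0$ and a decreasing sequence
\begin{equation}\label{en}
\e_n=4(\sinh 2h_0)^{3/2}\sqrt{k_n}\,e^{-k_nh_0}\left(1+\mathcal O(1/n)\right),
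\qquad n\ge n_0,
\end{equation}
such that each interval
\[
I_n=\left(\e_{n+1}+\e_{n+1}^{3/2},\ \e_n-\e_n^{3/2}\right)
\]
parameterizes a $C^\infty$ curve
$\e\mapsto(\eta,\psi,g,h)\in C^\infty(\T^2)^2\times\mathbb R^2$ of standing
waves of amplitude $\e$. Uniformly in $n$,
\begin{equation}\label{est}
\begin{aligned}
\eta&=\e\cos t\cos x+\mathcal O_{C^4}(\e^2),& h&=h_0+\mathcal O(\e^2),\\
\psi&=-\e\beta^{-1}\sin t\cos x+\mathcal O_{C^4}(\e^2),\qquad&
g&=\beta^{-1}+\mathcal O(\e^2).
\end{aligned}
\end{equation}
\end{theorem}

The admissible depths $h_0$ are dense in $(0,\infty)$. The excluded amplitudes
form windows that accumulate only at zero, and their measure in $(0,r)$ is
$\mathcal O(r^{3/2})$. Along the $n$-th curve the amplitude changes by a factor
that grows exponentially with $n$. The ratio of depth to wavelength is allowed
to vary along a curve. After rescaling, this gives smooth families on any given
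layer of water, with varying wavelength. We make no claim about families in which
both depth and wavelength are fixed, nor about the amplitudes in the windows.

The later existence results include surface tension \cite{AB} and
quasi-periodic motion \cite{BM,BBHM}. They also hold on Cantor sets of
parameters. The computations in \cite{WY,AW} relate small divisors to gaps and
imperfect bifurcations in the solution curves. We know of no earlier proof that
the standing gravity waves contain a continuous curve, apart from those generated
by symmetries. The closest work is \cite{PT}. Imposing constraints on the
pressure gradient in advance is a device of that paper, and our constraint is of
the same kind. The changes of variables in Sections 1 and 3 are modeled on
\cite{PT,IPT}, and we use the linearization of \cite{La} as in \cite{AB}.

The mechanism is the following. After changes of variables, the eigenvalues of
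the linearized operator behave for large $k$ like
\[
k-\Omega j^2+\kappa-2ke^{-2kh},
\]
where $\Omega$ and $\kappa$ depend on the wave. For irrational $\Omega$ the
numbers $k-\Omega j^2$ are dense in $\mathbb R$. For $\Omega=p/q$ they lie in
$q^{-1}\mathbb Z$, and only the modes $(j_n,k_n)$ are dangerous. In contrast with
\cite{GA}, the shift $\kappa$ vanishes at rest. It is created by the wave itself:
\[
\kappa=\kappa_*\e^2+\mathcal O(\e^3),\qquad
\kappa_*=\frac{(\beta^{-1}-\beta)^3}{64}=\frac1{8\sinh^32h_0}>0 .
\]
Thus each dangerous eigenvalue crosses zero once, near $\e_n$, and there is a
spectral gap between consecutive crossings.

Section 1 introduces the constraint and reduces the linearized equation to a
scalar one. Section 2 constructs a formal solution and deduces the theorem from
the later propositions. Sections 3 and 4 invert the scalar operator, first on
short waves and then on the resonant modes. Section 5 brings in the depth, and
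Section 6 carries out the iteration. Section 7 returns to physical units.

\section{Setting the problem}

We write $\|\cdot\|_s$ for the norm of $H^s(\T^2)$, adding the absolute value of
any real component. The symbol $\av\cdot$ is the average over $\T^2$, or over the
variable shown as a subscript. The operator $|D|$ acts on the space variable, and
$f\circ X$ means $f(t,X(t,\cdot))$. Constants may depend on $\beta$ but never on
$\e$.

We use the language of \cite{Ha}. A map $P$ between spaces of smooth functions is
\emph{smooth tame} if it is $C^\infty$, and if it and each of its derivatives
satisfy locally an estimate $\|P(f)\|_s\le C_s(1+\|f\|_{s+\sigma})$ with $\sigma$
independent of $s$. Products, compositions, inverses of diffeomorphisms and flows
of vector fields are smooth tame. The Nash--Moser theorem
\cite[II.3.1.1, III.1.1.1]{Ha} states the following: if $P$ is smooth tame, and
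$DP$ has a continuous tame family of inverses on an open set, then $P$ is locally
invertible there with smooth tame inverse.

Let $\mathsf y(t,\xi)$ be small and even in both variables, and set
\[
d(t)=h+\av{\mathsf y}_\xi,\qquad \mathsf x=\xi+\mathcal C_d\mathsf y,
\]
where $\mathcal C_d1=0$ and $\mathcal C_d\cos k\xi=\coth(kd)\sin k\xi$. Then
$\mathsf x+i\mathsf y$ is the boundary value of a conformal map from a strip of
width $d$ onto the fluid domain with bottom $-h$ and surface
$\eta=\mathsf y\circ\mathsf x^{-1}$. Hence
\begin{equation}\label{DN}
(G\psi)\circ\mathsf x=\mathsf x_\xi^{-1}|D|\tanh(d|D|)(\psi\circ\mathsf x).
\end{equation}
The derivative of $\mathsf y\mapsto\eta$ is given by
$\hat\eta\circ\mathsf x=\hat{\mathsf y}-\mathsf y_\xi\hat{\mathsf x}/\mathsf x_\xi$.
The right side is the identity plus an operator of order zero with small norm on
$L^2$. It is inverted by a Neumann series, and differentiating the equation gives
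tame estimates because the commutators have lower order. By the Nash--Moser
theorem, $\mathsf x$ and $d$ are smooth tame functions of $(\eta,h)$ near
$(0,h_0)$; compare \cite[Appendix A]{BBHM}. In particular, $F$ is smooth tame.

For any small $u$ satisfying (\ref{sym}), not necessarily a solution, define
\[
B=\frac{G\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,\qquad
a=g+B_t+VB_x .
\]
Let $X^0_t=V\circ X^0$ with $X^0(0,\alpha)=\alpha$. Since $V$ is odd in $t$, the
flow $X^0$ is even in $t$. Thus $X^0(\pi,\alpha)=X^0(-\pi,\alpha)$, and $X^0$ is
$2\pi$-periodic in $t$.

\begin{definition}
The \emph{effective squared frequency} is
\[
\Omega(u,g,h)=\av b_\alpha,\qquad\text{where}\quad
b(\alpha)=\left\langle\left(a\circ X^0/X^0_\alpha\right)^{1/2}\right\rangle_t^{-2}.
\]
\end{definition}

At rest $\Omega=1/g$. Moreover, $\Omega$ is a smooth function of $g$ and of the
two continuous functions $X^0_\alpha$ and $(B_t+VB_x)\circ X^0$, which do not
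involve $g$. By the ordinary implicit function theorem, the constraint
\begin{equation}\label{con}
\Omega(u,g,h)=\beta
\end{equation}
determines a smooth tame function $g=\mathbf g(u,h)$ with
$\mathbf g(0,h)=1/\beta$. We impose (\ref{con}) from now on.

Let $\chi$ be the inverse of the diffeomorphism
$\alpha\mapsto\beta^{-1}\int_0^\alpha b$. We relabel the particles by setting
\[
X(t,\alpha)=X^0(t,\chi(\alpha)),\qquad m=X_\alpha/(a\circ X).
\]
The function $m$ is even in both variables. Since $\chi'=\beta/b(\chi)$,
\begin{equation}\label{norm}
\av{m^{-1/2}}_t=\beta^{-1/2}\qquad\text{for every }\alpha .
\end{equation}

Let $L=\partial_uF(u,g,h)$. To $\hat u=(\hat\eta,\hat\psi)$ and $f=(f_1,f_2)$ we
associate
\begin{align*}
U&=(\hat\psi-B\hat\eta)\circ X,&\zeta&=X_\alpha\,\hat\eta\circ X,\\
\tilde f_1&=X_\alpha\,f_1\circ X,&\tilde f_2&=(f_2-Bf_1)\circ X .
\end{align*}
The function $U$ lies in the space $\mathcal Y$ of smooth functions that are odd
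in $t$ and even in $\alpha$. This space has the basis
$e_{j,k}=\sin jt\cos k\alpha$, with $j\ge1$ and $k\ge0$.

\begin{lemma}\label{lin}
The equation $L\hat u=f$ is equivalent to
\[
\cL U=\partial_t(m\tilde f_2)-\tilde f_1,\qquad \zeta=m(\tilde f_2-U_t),
\]
where
\[
\cL=\partial_tm\partial_t+|D|+R,\qquad
RU=\int_0^{2\pi}\mathsf k(t,\alpha,\alpha')U(t,\alpha')\,d\alpha' .
\]
The kernel $\mathsf k\in C^\infty(\T^3)$ is symmetric in $(\alpha,\alpha')$ and
is a smooth tame function of $(u,h)$.
\end{lemma}

\begin{proof}
The shape derivative of $G\psi$ in the direction $\hat\eta$ is
$-G(B\hat\eta)-(V\hat\eta)_x$, see \cite{La}. With $\omega=\hat\psi-B\hat\eta$,
the equation $L\hat u=f$ therefore reads
\[
\hat\eta_t+(V\hat\eta)_x-G\omega=f_1,\qquad
\omega_t+V\omega_x+a\hat\eta=f_2-Bf_1 .
\]
Composing with $X$ gives $\zeta_t-\Gamma U=\tilde f_1$ and
$U_t+\zeta/m=\tilde f_2$, where $\Gamma U=X_\alpha(G\omega)\circ X$. It remains to
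identify $\Gamma$. With $\Xi=\mathsf x^{-1}\circ X$, formula (\ref{DN}) gives
\begin{equation}\label{Gam}
\begin{aligned}
\Gamma U&=\Xi_\alpha\left[|D|\tanh(d|D|)(U\circ\Xi^{-1})\right]\circ\Xi\\
&=-\partial_\alpha\int_0^{2\pi}
\mathcal G_d\big(\Xi(\alpha)-\Xi(\alpha')\big)U_\alpha(\alpha')\,d\alpha',
\end{aligned}
\end{equation}
where $\mathcal G_d(\theta)=\pi^{-1}\sum_{k\ge1}k^{-1}\tanh(kd)\cos k\theta$.
This function differs from $\mathcal G_\infty=-\pi^{-1}\log|2\sin(\theta/2)|$ by a
smooth function of $(d,\theta)$. The quotient of
$\sin\frac12(\Xi(\alpha)-\Xi(\alpha'))$ by $\sin\frac12(\alpha-\alpha')$ is smooth
and close to one. Hence $\Gamma=|D|+R$ with
\[
\mathsf k=\partial_\alpha\partial_{\alpha'}\left[
\mathcal G_d\big(\Xi(\alpha)-\Xi(\alpha')\big)-\mathcal G_\infty(\alpha-\alpha')\right],
\]
and this kernel has the stated properties.
\end{proof}

\section{The approximate solution}

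Set $u=\e v$ with $\ell(v)=1$, and let $z=(v,h)$. We have to solve
\[
\Phi(\e,z):=\e^{-1}F\big(\e v,\mathbf g(\e v,h),h\big)=0 .
\]
Since $F(0,g,h)=0$, the map $\Phi$ is smooth tame across $\e=0$. It vanishes at
$(0,z_*)$, where
\[
z_*=(v_*,h_0),\qquad v_*=(\cos t\cos x,\ -\beta^{-1}\sin t\cos x).
\]
At this point $\cL$ is the operator $\cL_0=\beta\partial_t^2+|D|\tanh(h_0|D|)$,
with eigenvalues
\[
\lambda_{j,k}=k\tanh(kh_0)-\beta j^2,\qquad j\ge1,\ k\ge0 .
\]

\begin{lemma}\label{arith}
The only zero eigenvalue is $\lambda_{1,1}$. For any $n_1$, the eigenvalues with
$(j,k)$ different from $(1,1)$ and from the $(j_n,k_n)$, $n\ge n_1$, are bounded
away from zero.
\end{lemma}

\begin{proof}
The cases $k=0,1$ are clear. Suppose that $\lambda_{j,k}=0$ with $k\ge2$. The
number $e^{2h_0}=(1+\beta)/(1-\beta)$ is a fraction $r/s$ with $r>s\ge1$ coprime,
and
\[
k(r+s)(r^k-s^k)=j^2(r-s)(r^k+s^k).
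\]
If $k=2$, then $j^2=2(r+s)^2/(r^2+s^2)\in(2,4)$, which is impossible. Let
$k\ge3$. Since $\gcd(r^k-s^k,r^k+s^k)\le2$, the number $r^k+s^k$ divides
$2k(r+s)$. For $r\ge3$ this fails: $r^2-rs+s^2>6$ when $k=3$, and $r^k>4kr$ when
$k\ge4$. For $(r,s)=(2,1)$ it forces $k=3$, and then $j^2=7$.

If $k\ne\beta j^2$, then $|k-\beta j^2|\ge1/q$, so $|\lambda_{j,k}|\ge1/(2q)$ for
large $k$. For bounded $k$ we have $\lambda_{j,k}\to-\infty$ as $j\to\infty$. Only
finitely many eigenvalues remain, and they are nonzero.
\end{proof}

The operator $D_z\Phi(0,z_*)$, which acts on pairs $(\hat v,\hat h)$ with
$\ell(\hat v)=0$, is a bijection between the corresponding spaces of
trigonometric polynomials. Indeed, on a mode with $j\ge1$ and $(j,k)\ne(1,1)$ it is
a $2\times2$ matrix of determinant $\lambda_{j,k}/\beta$. On the modes with $j=0$
it is $\hat\eta\mapsto\hat\eta/\beta$. On the mode $(1,1)$ the unknowns are
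$\hat h$ and the coefficient $c$ of $\hat\psi$, and the operator is
\[
(c,\hat h)\mapsto\big(-\beta c+(\beta^{-1}-\beta)\hat h,\ c\big).
\]
This is the transversality condition for the depth.

Every object in Section 1 is built from $u$ by products, Fourier multipliers,
integrations, and compositions or inversions of maps close to the identity. These
operations preserve the class of formal series in $\e$ whose coefficients are
trigonometric polynomials. Consequently $\Phi=0$ has a unique formal solution of
this class that starts at $z_*$. Its Taylor polynomial $z^{(K)}_\e$ of degree $K$
satisfies
\begin{equation}\label{res}
\|\Phi(\e,z_\e^{(K)})\|_s\le C_{K,s}\,\e^{K+1}.
\end{equation}

Let $\sum\e^i\cL_i$ be the expansion of $\cL$ along the formal solution. By the
first line of (\ref{Gam}), each $\cL_i$ is a \emph{band matrix} in the basis
$e_{j,k}$: it changes $(j,k)$ by a bounded amount. Replacing $(\e,v(t,x))$ by
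$(-\e,-v(t,x+\pi))$ translates $u$ by $\pi$, and our constructions commute with
this translation. By uniqueness, the series of $g$ and $h$ are even in $\e$, and
$\cL_1$ changes the parity of $k$. In particular, $\cL_1$ has zero diagonal.

To first order, $V=\e\beta^{-1}\sin t\sin x$ and $B=-\e\sin t\cos x$. Hence
\[
X^0_\alpha=1+\e\beta^{-1}(1-\cos t)\cos\alpha,\qquad
a=\beta^{-1}(1-\e\beta\cos t\cos x)
\]
to this order. Write $m=\beta(1+\e m_1+\e^2m_2+\dots)$. Condition (\ref{norm})
says that $\av{m_1}_t=0$ and $\av{m_2}_t=\frac34\av{m_1^2}_t$. Therefore
\begin{equation}\label{m12}
m_1=\mu\cos t\cos\alpha,\qquad \av{m_2}=\frac{3\mu^2}{16},\qquad
\mu=\beta-\beta^{-1}.
\end{equation}

\begin{definition}
For $K\ge3$, let $\cU_\e(K,\sigma)$ be the set of smooth $z$ with
$\|z-z_\e^{(K)}\|_\sigma<\e^K$. A statement holds \emph{near the approximate
solution} if, for some $K$ and $\sigma$, it holds uniformly for small $\e>0$ and
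$z\in\cU_\e(K,\sigma)$. We write $[z]_s=1+\|z\|_s$.
\end{definition}

For small $\e$ these sets shrink when $K$ or $\sigma$ increases, and we shall
increase them finitely many times. On $\cU_\e(K,\sigma)$ with $\sigma$ large, a
smooth tame function of $(\e,z)$ agrees with its formal expansion up to
$\mathcal O(\e^K)$ in any given norm.

\medskip
\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{kn} provides the numbers $\e_n$ and the formula (\ref{en}). For
$\e\in\bigcup I_n$, Propositions \ref{inv} and \ref{bif} invert $D_z\Phi$ near the
approximate solution, with bounds that are polynomial in $1/\e$. Proposition
\ref{NM} then gives, for large $n$, a smooth curve $z(\e)$, $\e\in I_n$, of zeros
of $\Phi$, with $\|z(\e)-z^{(3)}_\e\|_6\le\e^3$. The triple $u=\e v$,
$g=\mathbf g(u,h)$, $h$ is a standing wave of amplitude $\e$. The estimates
(\ref{est}) follow from $H^6\subset C^4$ and the evenness of the series of $g$ and
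$h$.
\end{proof}

\section{The short waves}

Here we use the rationality of $\beta$ to invert $\cL$ modulo regularizing
operators. The results of this section hold for all small $\e>0$.

\begin{definition}\label{ord}
A family of linear operators $A(\e,z)$ on $\T^2$ has \emph{order $r$} if the
following bounds hold near the approximate solution, uniformly in $\e$.

(i) For each real $s$, the norm of $A:H^{s+r}\to H^s$ is bounded in terms of $s$
and of finitely many derivatives of $z$.

(ii) There is $\sigma$ such that
$\|AU\|_s\le C_s\left(\|U\|_{s+r}+[z]_{s+\sigma}\|U\|_\sigma\right)$ for all
$s\ge0$.
\end{definition}

Orders add under composition. Multiplications, changes of variables and integral
operators such as $R$ have order zero, provided that the factor, the
diffeomorphism or the kernel is a smooth tame function of $(\e,z)$.

On positive spatial frequencies the principal part of $\cL$ is
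\[
\mathcal S=\partial_tm\partial_t-i\partial_\alpha ,
\]
a Schr\"odinger operator in which $\alpha$ is the evolution variable. We let it
act on all complex functions on $\T^2$.

\begin{lemma}\label{conj}
There is an operator $T$, with $T$ and $T^{-1}$ of order zero, such that
\[
T^{-1}\mathcal ST=\cD+W,\qquad
\cD=\beta\partial_\tau^2-i\partial_\alpha+\kappa .
\]
The constant $\kappa$ equals $\kappa_*\e^2+\mathcal O(\e^3)$. The function
$W(\tau,\alpha)$ satisfies $\av W_\tau=0$, and $\e^{-1}W$ is a smooth tame
function of $(\e,z)$.
\end{lemma}

\begin{proof}
Set $\rho=(\beta/m)^{1/2}$ and $\tau=\int_0^t\rho\,dt'$. By (\ref{norm}), $\tau-t$
is periodic. Let $\phi$ satisfy $\phi_t=\rho\tau_\alpha/(2\beta)$. The right side
is odd in $t$, so $\phi$ is periodic. Define
\[
TY=A\,Y(\tau,\alpha),\qquad A=\rho^{1/2}e^{i\phi}.
\]
In $\mathcal STY$ the coefficient of $Y_{\tau\tau}$ is $m\rho^2A=\beta A$. The
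coefficient of $Y_\tau$ is
\[
(m\rho)_tA+2m\rho A_t-i\tau_\alpha A=i\left(2\beta\phi_t/\rho-\tau_\alpha\right)A=0.
\]
The coefficient of $Y$ is $A\tilde W$, where
\[
\tilde W=A^{-1}\big((mA_t)_t-iA_\alpha\big)
=\rho^{-1/2}\big(m(\rho^{1/2})_t\big)_t-m\phi_t^2+\phi_\alpha .
\]
The imaginary part has canceled because $2(\rho m\phi_t)_t=\rho_\alpha$.

Let $\kappa=\av{\rho\tilde W}$, which is the average of $\tilde W$ in the
variables $(\tau,\alpha)$. Adding a periodic function of $\alpha$ to $\phi$ adds
its derivative to $\tilde W$. We use this freedom to arrange that
$W=\tilde W-\kappa$ has zero mean in $\tau$ for every $\alpha$. At $\e=0$ we have
$m=\beta$ and $W=0$, so $\e^{-1}W$ is smooth tame.

Two integrations by parts give $\av{\rho\phi_\alpha}=\av{\tau_\alpha\phi_t}$, and
hence
\[
\kappa=\frac14\left\langle\frac{\rho\,\tau_\alpha^2}{\beta}
-\frac{\beta\rho_t^2}{\rho^3}\right\rangle .
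\]
By (\ref{m12}), to first order $\tau_\alpha=\frac12\e\mu\sin t\sin\alpha$ and
$\rho_t=\frac12\e\mu\sin t\cos\alpha$. Thus
$\kappa=\e^2\mu^2(\beta^{-1}-\beta)/64+\mathcal O(\e^3)$, as claimed.
\end{proof}

For $\bn=(j,k)\in\mathbb Z^2$, the eigenvalues of $\cD$ are $\Lambda_\bn+\kappa$,
where $\Lambda_\bn=k-\beta j^2\in q^{-1}\mathbb Z$. For small $\e$ we obtain the gap
\begin{equation}\label{gap}
|\Lambda_\bn+\kappa|\ge
\begin{cases}
c(1+|\Lambda_\bn|)&\text{if }\Lambda_\bn\ne0,\\
c\,\e^2&\text{if }\Lambda_\bn=0 .
\end{cases}
\end{equation}
In particular, $\e^2\cD^{-1}$ has order zero.

\begin{lemma}\label{sep}
We have $\cD^{-1}W\cD^{-1}=Z_1+Z_2$, where $\e Z_1$ has order $-1/2$, and $\e^3Z_2$
has order $-N$ for every $N$.
\end{lemma}

\begin{proof}
The entries of this operator are
$\hat W(\bn-\bn')/\big((\Lambda_\bn+\kappa)(\Lambda_{\bn'}+\kappa)\big)$, and they
vanish when $j=j'$. Let $j\ne j'$ and put $\Delta=1+|\bn-\bn'|$. Then
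\[
\beta|j+j'|\le\beta|j^2-j'^2|\le|\Lambda_\bn|+|\Lambda_{\bn'}|+|k-k'| .
\]
Together with $|k|\le|\Lambda_\bn|+\beta j^2$, this implies
\begin{equation}\label{far}
(1+|\bn|)^{1/2}\le C\Delta\left(1+|\Lambda_\bn|+|\Lambda_{\bn'}|\right).
\end{equation}
Let $Z_2$ consist of the entries with $\Lambda_\bn=\Lambda_{\bn'}=0$, and $Z_1$ of
the others. By (\ref{gap}) and (\ref{far}), the entries of $Z_1$ and $Z_2$ are
bounded respectively by
\[
C\e^{-2}\frac{\Delta\,|\hat W(\bn-\bn')|}{(1+|\bn|)^{1/2}}
\qquad\text{and}\qquad
C_N\e^{-4}\frac{\Delta^{2N}|\hat W(\bn-\bn')|}{(1+|\bn|)^{N}} .
\]
Since $\e^{-1}W$ is smooth tame, Young's inequality gives the claim. For property
(i) one uses $(1+|\bn|)^s\le(1+|\bn'|)^s\Delta^{|s|}$. For (ii) one also uses
$(1+|\bn|)^s\le C_s\big((1+|\bn'|)^s+\Delta^s\big)$, valid for $s\ge0$.
\end{proof}

\begin{proposition}\label{par}
For each integer $N\ge1$ there are operators $E$, $\mathcal R$, $\mathcal R'$, of
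orders $0$, $-1/2$, $-N$, such that every distribution $U$ that is even in
$\alpha$ satisfies
\begin{equation}\label{param}
U=\e^{-3}E\cL U+\mathcal RU+\e^{-3}\mathcal R'U .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi_+=(1+\operatorname{sgn}D)/2$. Since $-i\partial_\alpha\Pi_+=\Pi_+|D|$,
\begin{equation}\label{SK}
\mathcal S\Pi_+=\Pi_+\cL+\cK,\qquad \cK=\partial_t[m,\Pi_+]\partial_t-\Pi_+R .
\end{equation}
Call an operator $A$ \emph{$\alpha$-smoothing of order $r$} if $A\partial_\alpha^l$
has order $r$ for all $l\ge0$. The kernel of $[m,\Pi_+]$ is a multiple of the
smooth function $(m(t,\alpha)-m(t,\alpha'))\cot\frac12(\alpha-\alpha')$. Therefore
$\cK$ is $\alpha$-smoothing of order $2$.

We remove $\cK$ by the usual argument of partial hypoellipticity. With
$\mathcal A=1-\partial_t^2-\partial_\alpha^2$, the definition of $\cL$ gives
\[
I=\Theta-\mathcal A^{-1}m^{-1}\cL,\qquad
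\Theta=\mathcal A^{-1}\left(1-\partial_\alpha^2+m^{-1}(m_t\partial_t+|D|+R)\right).
\]
An $\alpha$-smoothing operator remains so, with the same order, when it is
multiplied on the right by $\partial_\alpha$, by $|D|$, by $R$, or by a smooth tame
function. In the last case this is the Leibniz rule. Right multiplication by
$\mathcal A^{-1}$ lowers the order by two, and by $\partial_t$ raises it by one. So
right multiplication by $\Theta$ lowers the order by one, and
\begin{equation}\label{K}
\cK=\cK\Theta^{N+2}-\Big(\sum_{i=0}^{N+1}\cK\Theta^i\mathcal A^{-1}m^{-1}\Big)\cL .
\end{equation}
Here $\cK\Theta^{N+2}$ has order $-N$, and the sum has order zero.

Now put $Y=T^{-1}\Pi_+U$ and $H=(\cD+W)Y=T^{-1}\mathcal S\Pi_+U$. Using the identity
$Y=\cD^{-1}(H-WY)$ twice, we find
\[
Y=(\cD^{-1}-Z_1-Z_2)H+Z_1WY+Z_2WY .
\]
By Lemma \ref{sep}, the operator $\e^3(\cD^{-1}-Z_1-Z_2)$ has order zero, $Z_1W$
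has order $-1/2$, and $\e^2Z_2W$ has order $-N$. We express $H$ through (\ref{SK})
and (\ref{K}). Since $U(t,\alpha)=TY(t,\alpha)+TY(t,-\alpha)$, this proves
(\ref{param}).
\end{proof}

\section{The resonant modes}

It remains to exclude a kernel. Let $\Pi$ be the orthogonal projection on
$e_{1,1}$, and set
\[
\cM=\cL+\Pi,\qquad \cM_0=\cL_0+\Pi .
\]
Let $P$ be the projection on the modes $e_{j_n,k_n}$ with $n\ge n_1$, and let
$Q=I-P$. By Lemma \ref{arith}, $\cM_0^{-1}Q$ is bounded on every $H^s$. The
distance between consecutive resonant modes tends to infinity, the $\cL_i$ are
band matrices, and $\cL_1$ has zero diagonal. Hence, for large $n_1$, we have
$P\cL_1P=0$, and the operator
\[
Z=P\left(\cL_2-\cL_1\cM_0^{-1}Q\cL_1\right)P
\]
is diagonal. Let $\kappa_n$ be its entry at $(j_n,k_n)$.

\begin{lemma}\label{kn}
We have $\kappa_n=\kappa_*+\mathcal O(1/n)$. For large $n$, the positive numbers
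$\e_n$ defined by $\lambda_{j_n,k_n}+\kappa_n\e_n^2=0$ satisfy (\ref{en}).
\end{lemma}

\begin{proof}
Write $(j,k)=(j_n,k_n)$. For $i=1,2$ we have
$\cL_i=\beta\partial_tm_i\partial_t+R_i$, where $R_i$ is a band matrix with a
smooth kernel. The entries of $R_i$ decay faster than any power of $k$, and so does
$k(1-\tanh kh_0)$. We may neglect these terms, since the other entries are
$\mathcal O(k)$. From (\ref{m12}),
\[
\beta\partial_tm_1\partial_te_{j,k}
=-\frac{\beta\mu}4\sum_{\delta,\delta'=\pm1}j(j+\delta)\,e_{j+\delta,k+\delta'} .
\]
Up to a negligible error, the eigenvalue of $\cM_0$ at $(j+\delta,k+\delta')$ is
$\delta'-\beta(1+2\delta j)$. Therefore
\begin{align*}
\kappa_n&=-\beta j^2\av{m_2}-\frac{\beta^2\mu^2j^2}{16}
\sum_{\delta,\delta'=\pm1}\frac{(j+\delta)^2}{\delta'-\beta(1+2\delta j)}
+\mathcal O(j^{-1})\\
&=-\frac{3\beta\mu^2j^2}{16}+\frac{\beta\mu^2j^2}{32}
\sum_{x=1\pm2j}\frac{\beta^2x(x+1)^2}{\beta^2x^2-1}+\mathcal O(j^{-1}).
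\end{align*}
The last summand is
$x+2+(1+\beta^{-2})x^{-1}+2\beta^{-2}x^{-2}+\mathcal O(|x|^{-3})$. So the sum equals
\[
6+\frac{\beta^{-2}-1}{2j^2}+\mathcal O(j^{-3}).
\]
The terms of size $j^2$ cancel, and what is left is
$\mu^2(\beta^{-1}-\beta)/64=\kappa_*$. Finally,
$\lambda_{j,k}=-2k/(e^{2kh_0}+1)$, which gives (\ref{en}).
\end{proof}

We fix $n_1$ so large that, for $n\ge n_1$, we have $\kappa_n\ge\kappa_*/2$, the
$\e_n$ decrease, and the windows $|\e-\e_n|\le\e_n^{3/2}$ are disjoint. Let
$\mathcal E=\bigcup_{n\ge n_1}I_n$. For $\e\in\mathcal E$ and $n\ge n_1$,
\begin{equation}\label{win}
\left|\lambda_{j_n,k_n}+\kappa_n\e^2\right|
=\kappa_n|\e-\e_n|(\e+\e_n)\ge c\,\e^{5/2}.
\end{equation}
Indeed, $|\e-\e_n|\ge(\e/2)^{3/2}$ if $\e_n\ge\e/2$, and $|\e-\e_n|\ge\e/2$
otherwise.

\begin{proposition}\label{inv}
For $\e\in\mathcal E$, near the approximate solution, $\cM$ is bijective on
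$\mathcal Y$. There are constants $\sigma$ and $M_s$ such that, for all $s\ge0$,
\begin{equation}\label{tame}
\|\cM^{-1}f\|_s\le C_s\e^{-M_s}
\left(\|f\|_{s+\sigma}+[z]_{s+\sigma}\|f\|_\sigma\right).
\end{equation}
\end{proposition}

\begin{proof}
Let $U\in\mathcal Y$ and $f=\cM U$. We apply Definition \ref{ord}(i) to
(\ref{param}). The term $\|\mathcal RU\|_N\le C\|U\|_{N-1/2}$ carries no negative
power of $\e$, and is absorbed by interpolation. For each fixed $N$ this gives
\begin{equation}\label{high}
\|U\|_N\le C_N\e^{-3}\left(\|f\|_N+\|U\|_0\right)
\end{equation}
near the approximate solution. We claim that
\begin{equation}\label{low}
\|U\|_0\le\e^{-3}\|f\|_{72}.
\end{equation}

Suppose instead that $\|U\|_0=1$ and $\|f\|_{72}<\e^3$. Then
$\|U\|_{72}\le C\e^{-3}$ by (\ref{high}), and interpolation gives
$\|U\|_6\le C\e^{-1/4}$. This bound allows us to treat $\cM$ as a regular
perturbation of $\cM_0$. By Lemma \ref{lin},
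\[
\cM=\cM_0+\e\cL_1+\e^2\cL_2+\mathcal O(\e^3)
\]
as operators from $H^{s+2}$ to $H^s$, for $0\le s\le4$. Applying $\cM_0^{-1}Q$ to
$\cM U=f$ we obtain $\|QU\|_4\le C\e^{3/4}$, and so $\|PU\|_0\ge1/2$. Using the
same equation again,
\[
\left\|QU+\e\cM_0^{-1}Q\cL_1PU\right\|_2\le C\e^{7/4}.
\]
We insert these two estimates in $P\cM U=Pf$. Since $P\cL_1P=0$, the result is
\[
\|(\cL_0+\e^2Z)PU\|_0\le C\e^{11/4}.
\]
By (\ref{win}) the left side is at least $c\,\e^{5/2}/2$. This is impossible for
small $\e$, and (\ref{low}) is proved.

Thus $\cM$ is injective. It is also symmetric, so (\ref{low}) and the Hahn--Banach
theorem give, for each $f\in\mathcal Y$, a solution $U\in H^{-72}$ of $\cM U=f$
with the same parities. Each use of (\ref{param}) gains half a derivative, so $U$
is smooth.

Finally, Definition \ref{ord}(ii) applied to (\ref{param}) with $N=1$ gives, for
some $\sigma_1$,
\[
\|U\|_s\le C_s\e^{-3}\Big(\|f\|_s+\|U\|_{s-1/2}
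+[z]_{s+\sigma_1}\big(\|f\|_{\sigma_1}+\|U\|_{\sigma_1}\big)\Big).
\]
We absorb $\|U\|_{s-1/2}$ by interpolation, at the cost of $\|U\|_0$ times a power
of $1/\e$ that depends on $s$. The norms $\|U\|_0$ and $\|U\|_{\sigma_1}$ are
controlled by (\ref{low}) and (\ref{high}). This proves (\ref{tame}).
\end{proof}

\begin{remark}
The constraint (\ref{con}) is responsible for the cancellation of the terms of size
$j^2$ in Lemma \ref{kn}. The limit of $\kappa_n$ agrees with the constant obtained
by a different computation in Lemma \ref{conj}.
\end{remark}

\section{The bifurcation equation}

We now remove the projection $\Pi$ by varying the depth. At the linear level this
is a system of three scalar equations.

\begin{proposition}\label{bif}
For $\e\in\mathcal E$, near the approximate solution, $D_z\Phi(\e,z)$ is bijective,
and its inverse satisfies an estimate of the form (\ref{tame}).
\end{proposition}

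\begin{proof}
In the notation of Lemma \ref{lin}, let $c(\hat v)$ be the coefficient of $e_{1,1}$
in the function $U$ associated with $\hat v$. Let $w_0$ be the right side $f$ for
which $\tilde f_1=-e_{1,1}$ and $\tilde f_2=0$. Define
\[
\tilde L\hat v=L\hat v+c(\hat v)w_0 .
\]
Lemma \ref{lin} holds for $\tilde L$ with $\cM$ in place of $\cL$. By Proposition
\ref{inv}, $\tilde L$ is bijective and its inverse satisfies (\ref{tame}), with new
constants. By the chain rule,
\[
D_z\Phi\,(\hat v,\hat h)=L\hat v+\hat hw_1+\hat gw_2,\qquad
\hat g=\e\,\partial_u\mathbf g\,\hat v+\partial_h\mathbf g\,\hat h,
\]
where $w_1=\e^{-1}\partial_hF$ and $w_2=\e^{-1}\partial_gF$ are smooth tame in
$(\e,z)$. Thus $D_z\Phi\,(\hat v,\hat h)=f$ holds if and only if
\[
\hat v=\tilde L^{-1}\big(f+\hat cw_0-\hat hw_1-\hat gw_2\big)
\]
and the numbers $(\hat c,\hat h,\hat g)$ solve
\begin{equation}\label{3x3}
c(\hat v)=\hat c,\qquad \ell(\hat v)=0,\qquad
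\e\,\partial_u\mathbf g\,\hat v+\partial_h\mathbf g\,\hat h=\hat g .
\end{equation}

The functionals in (\ref{3x3}) are uniformly bounded on some $H^{\sigma_2}$. There
are $M$ and $\sigma_3$ such that $\tilde L^{-1}:H^{\sigma_3}\to H^{\sigma_2}$ has
norm at most $\e^{-M}$ near the approximate solution. At $(0,z_*)$ the operator
$\tilde L$ is bijective on trigonometric polynomials, by Lemma \ref{arith}. So the
equations $\tilde Lv_i=w_i$ have formal solutions whose coefficients are
trigonometric polynomials. Truncate them at degree $M$, and increase $K$ beyond $M$
and $\sigma$ accordingly. The errors in these equations are then
$\mathcal O(\e^{M+1})$ in $H^{\sigma_3}$. It follows that $\tilde L^{-1}w_i$ differs
from the constant term of $v_i$ by $\mathcal O(\e)$ in $H^{\sigma_2}$.

Hence the $3\times3$ matrix of (\ref{3x3}) converges, as $\e\to0$, to the matrix of
the same system at $(0,z_*)$. A null vector of the limit gives a trigonometric
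polynomial $(\hat v,\hat h)$ in the kernel of $D_z\Phi(0,z_*)$. By Section 2,
$\hat v=0$ and $\hat h=0$, and then $\hat c=\hat g=0$. The matrix therefore has a
uniformly bounded inverse, and
$|\hat c|+|\hat h|+|\hat g|\le C\e^{-M}\|f\|_{\sigma_3}$. The tame estimates for
$\tilde L^{-1}$ and for the $w_i$ complete the proof.
\end{proof}

\section{The Nash--Moser iteration}

The equation loses derivatives, so an iteration with smoothing is still needed.
However, (\ref{con}) holds exactly at every step, and no parameter has to be
discarded along the way. We follow the scheme of \cite{SR} and keep track of the
powers of $\e$.

\begin{proposition}\label{NM}
For all large $n$ there is a $C^\infty$ curve $z(\e)$, $\e\in I_n$, of smooth
solutions of $\Phi(\e,z)=0$, with $\|z(\e)-z_\e^{(3)}\|_6\le\e^3$.
\end{proposition}

\begin{proof}
By Proposition \ref{bif} and the tameness of $\Phi$, there are $K$, $M$, $\sigma_0$
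and $\sigma\ge6$ such that, for small $\e\in\mathcal E$ and $z$ in the convex set
$\cU=\cU_\e(K,\sigma)$,
\begin{gather*}
\|D_z\Phi^{-1}f\|_0\le\e^{-M}\|f\|_{\sigma_0},\qquad
\|D_z\Phi^{-1}\Phi\|_s\le C_s\e^{-M_s}[z]_{s+\sigma},\\
\|D_z\Phi\,y\|_{\sigma_0}\le C\|y\|_\sigma,\qquad
\|D_z^2\Phi\,(y,y)\|_{\sigma_0}\le C\|y\|_\sigma^2 .
\end{gather*}
Set $\nu=2M+M_{15\sigma}+K+1$, $\theta_0=\e^{-\nu}$ and
$\theta_{i+1}=\theta_i^{3/2}$. Let $J_\theta$ remove the Fourier modes with
$|(j,k)|>\theta$. Starting from $z_0=z_\e^{(K')}$ with $K'\ge6\sigma\nu$, define
\[
z_{i+1}=z_i-J_{\theta_i}y_i,\qquad y_i=D_z\Phi(\e,z_i)^{-1}\Phi(\e,z_i).
\]
Write $r_i=\|\Phi(\e,z_i)\|_{\sigma_0}$ and $A_i=[z_i]_{16\sigma}$. We prove by
induction that
\begin{equation}\label{ind}
z_i\in\cU,\qquad r_i\le\theta_i^{-6\sigma},\qquad A_i\le\theta_i^{4\sigma}.
\end{equation}
For $i=0$ this follows from (\ref{res}). Assume it up to the index $i$. Then
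$\|y_i\|_0\le\theta_i^{-5\sigma}$, so that
$\|z_{i+1}-z_i\|_{2\sigma}\le C\theta_i^{-3\sigma}$. Summing,
\begin{equation}\label{near}
\|z_{i+1}-z_0\|_{2\sigma}\le\theta_0^{-2\sigma}\le\e^{M+K+1},
\end{equation}
and $z_{i+1}\in\cU$. By Taylor's formula and the choice of $\nu$,
\begin{align*}
A_{i+1}&\le A_i+C\theta_i^\sigma\|y_i\|_{15\sigma}\le\theta_i^{2\sigma}A_i
\le\theta_{i+1}^{4\sigma},\\
r_{i+1}&\le C\theta_i^{-14\sigma}\|y_i\|_{15\sigma}+C\theta_i^{2\sigma}\|y_i\|_0^2
\le\tfrac12\theta_i^{-13\sigma}A_i+\tfrac12\theta_i^{3\sigma}r_i^2
\le\theta_{i+1}^{-6\sigma}.
\end{align*}
This proves (\ref{ind}).

Now fix $\e$ and any $s$. For large $i$ we have
$[z_{i+1}]_{s+\sigma}\le\theta_i^{2\sigma}[z_i]_{s+\sigma}$, and hence
$[z_i]_{s+\sigma}\le C(s,\e)\theta_i^{4\sigma}$. So the increments $z_{i+1}-z_i$ are
$\mathcal O(\theta_i^{6\sigma})$ in $H^s$ and $\mathcal O(\theta_i^{-5\sigma})$ in
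$L^2$. By interpolation they are summable in $H^{s/3}$. The limit $z(\e)$ is
therefore a smooth zero of $\Phi$. It satisfies (\ref{near}), and so it lies in
$\cU$ and obeys the stated estimate.

Next we show local uniqueness. Let $y$ be the difference of two zeros in $\cU$,
with $\|y\|_{2\sigma}\le3\e^{M+1}$. Taylor's formula and interpolation give
\[
\|y\|_0\le C\e^{-M}\|y\|_\sigma^2\le C\e^{-M}\|y\|_0\|y\|_{2\sigma}\le C\e\|y\|_0,
\]
so $y=0$.

The set of pairs $(\e,z)$ with $\e\in I_n$ and $z\in\cU_\e(K,\sigma)$ is open. On it
the inverses of $D_z\Phi$ are tame, and they are continuous by the resolvent
identity. The Nash--Moser theorem, applied to $(\e,z)\mapsto(\e,\Phi(\e,z))$, gives
a smooth local curve of zeros through each point $(\e,z(\e))$. The starting point
$z_\e^{(K')}$ is continuous in $\e$. By (\ref{near}) and local uniqueness, the local
curve coincides with $z(\cdot)$ near that point. Hence $z(\e)$ is smooth on $I_n$.
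\end{proof}

\section{Waves on a fixed layer}

The mean depth of a wave in Theorem \ref{main} is $h+\av\eta$. Given a depth $H$
and a gravity $g_*$, multiply lengths by $\gamma=H/(h+\av\eta)$ and times by
$(g\gamma/g_*)^{1/2}$. Both factors are smooth in $\e$, and we obtain the following
form of the result.

\begin{theorem}
For any depth $H>0$, gravity $g_*>0$ and rational $\beta\in(0,1)$, the layer of
mean depth $H$ carries a sequence of smooth curves of standing waves, parameterized
by the steepness $\e\in I_n$. Their wavelength and period are smooth functions of
$\e$, equal respectively to
\[
\frac{2\pi H}{h_0}+\mathcal O(\e^2)\qquad\text{and}\qquad
2\pi\sqrt{\frac{H}{g_*h_0\tanh h_0}}+\mathcal O(\e^2),
\]
where $\tanh h_0=\beta$. The limiting wavelengths are dense in $(0,\infty)$.
\end{theorem}

In the $n$-th window, the shift produced by the wave cancels the exponentially
small effect of the bottom on the mode $(j_n,k_n)$. We expect imperfect
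bifurcations there, like those computed in \cite{WY,AW}, but we have not proved
this. In deep water there is no depth to vary, and the existence of smooth families
remains open.

\begin{thebibliography}{99}

\bibitem{AW} A. Abassi, J. Wilkening. The semi-analytic theory and computation of
finite-depth standing water waves. arXiv:2401.00844.

\bibitem{AB} T. Alazard, P. Baldi. Gravity capillary standing water waves. Arch.
Ration. Mech. Anal. 217 (2015), 741--830.

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus, R. Montalto. Time quasi-periodic
gravity water waves in finite depth. Invent. Math. 214 (2018), 739--911.

\bibitem{BM} M. Berti, R. Montalto. Quasi-periodic standing wave solutions of
gravity-capillary water waves. Mem. Amer. Math. Soc. 263 (2020).

\bibitem{Co} P. Concus. Standing capillary-gravity waves of finite amplitude:
corrigendum. J. Fluid Mech. 19 (1964), 264--266.

\bibitem{GA} C. Garc\'{\i}a-Azpeitia. Standing waves in a counter-rotating vortex
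filament pair. arXiv preprint (2017).

\bibitem{Ha} R. S. Hamilton. The inverse function theorem of Nash and Moser. Bull.
Amer. Math. Soc. 7 (1982), 65--222.

\bibitem{IPT} G. Iooss, P. I. Plotnikov, J. F. Toland. Standing waves on an
infinitely deep perfect fluid under gravity. Arch. Ration. Mech. Anal. 177 (2005),
367--478.

\bibitem{Ki} H. Kielh\"ofer. Bifurcation of periodic solutions for a semilinear
wave equation. J. Math. Anal. Appl. 68 (1979), 408--420.

\bibitem{La} D. Lannes. Well-posedness of the water-waves equations. J. Amer.
Math. Soc. 18 (2005), 605--654.

\bibitem{PP} W. G. Penney, A. T. Price. Finite periodic stationary gravity waves in
a perfect liquid. Philos. Trans. Roy. Soc. London A 244 (1952), 254--284.

\bibitem{PT} P. I. Plotnikov, J. F. Toland. Nash--Moser theory for standing water
waves. Arch. Ration. Mech. Anal. 159 (2001), 1--83.

\bibitem{SR} X. Saint Raymond. A simple Nash--Moser implicit function theorem.
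Enseign. Math. 35 (1989), 217--226.

\bibitem{TK} I. Tadjbakhsh, J. B. Keller. Standing surface waves of finite
amplitude. J. Fluid Mech. 8 (1960), 442--451.

\bibitem{WY} J. Wilkening, J. Yu. Overdetermined shooting methods for computing
standing water waves with spectral accuracy. Comput. Sci. Discov. 5 (2012), 014017.

\end{thebibliography}

\end{document}
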